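# Minimax rates for multidimensional diffusions observed at low frequency

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax rates for estimating the diffusion coefficient and the drift of a reflected diffusion in $\mathbb R^d$ from observations at a fixed time lag. For a scalar diffusion coefficient of smoothness $s$, the interior rate is $N^{-s/(2s+d+2)}$. For a diffusion matrix in $d\ge2$ it is strictly slower, namely $N^{-s/(2s+d+4)}$. Non-reversible diffusions are covered under a Nyquist condition, which cannot be dropped. For reversible isotropic diffusions we also find the exact rates up to the boundary, which have an elbow at $d=2$. Finally, we show that the diffusion matrix is identified at every lag, and that the drift can be aliased only by a Killing field.

## 1. The problem and previous results

A stationary diffusion $dX_t=b(X_t)\,dt+\sqrt{2a(X_t)}\,dW_t$, reflected in a bounded domain of $\mathbb R^d$, is observed at times $0,D,\dots,ND$. The lag $D>0$ is fixed and $N\to\infty$. How well can $a\in H^s$ and $b\in H^{s-1}$ be estimated?

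For $d=1$, Gobet, Hoffmann and Reiß [4] proved that the minimax $L^2$ rates on interior subintervals are $N^{-s/(2s+3)}$ for $a$ and $N^{-(s-1)/(2s+3)}$ for $b$. The problem has remained open for $d\ge2$; see [3, 9].

Nickl [9] studied the model $a=fI$, $b=\nabla f$, with $f$ known near the boundary. He found the minimax rate for the transition operator. For $f$ he obtained a logarithmic rate in general, and an algebraic rate under a hypothesis related to the hot spots conjecture. Alberti, Barnes, Jambhale and Nickl [1] removed that hypothesis. Their rate for $f$, the best known to us, is
$$N^{-(s-1)/(2s+d+2)}\quad\text{in }L^1,\qquad s>\max(d/2+2,\,2d-1).$$

We know of no rates for matrix-valued $a$ or for non-reversible diffusions. In the non-reversible case even identification can fail. This is the aliasing problem [10], usually avoided by assuming reversibility [7].

## 2. Results

Let $\mathcal O\subset\mathbb R^d$ be a bounded connected open set with smooth boundary and outer normal $\nu$, normalised to have volume one. Reflection is in the conormal direction $-a\nu$, which is normal when $a$ is scalar.

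Let $\mu$ be the invariant density, put $A=\mu a$, and let $J=\mu b-\operatorname{div}A$ be the stationary probability current. Then $\operatorname{div}J=0$ and $J\cdot\nu=0$, and the generator is
$$Lu=a:\nabla^2u+b\cdot\nabla u=\mu^{-1}\big(\operatorname{div}(A\nabla u)+J\cdot\nabla u\big),\qquad \nu\cdot A\nabla u|_{\partial\mathcal O}=0 .$$
We use such triples $\theta=(A,\mu,J)$ as parameters. The data form a stationary Markov chain with transition operator $P=e^{DL}$. The diffusion is reversible if $J=0$. We call it isotropic if $A$ is scalar.

Fix $s>d/2+2$, $U>0$ and $0<\kappa<1$, and let
$$\mathcal B=\{\theta:\ \|A-I\|_{H^s}+\|\mu-1\|_{H^s}+\|J\|_{H^{s-1}}\le U,\ \ A\ge\kappa I,\ \ \mu\ge\kappa\}.$$
The radius $U$ is arbitrary. For $\Theta\subset\mathcal B$ and an open set $\Omega\subset\mathcal O$, put
$$\mathcal R_N(a;\Theta,\Omega)=\inf_{\hat a}\sup_{\theta\in\Theta}\big(\mathbb E_\theta\|\hat a-a\|_{L^2(\Omega)}^2\big)^{1/2},$$
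and define $\mathcal R_N(b;\Theta,\Omega)$ in the same way.

**Theorem 1 (interior rates).** *Let $\Omega\Subset\mathcal O$ be open and nonempty. There is $c_0=c_0(\mathcal O,\Omega,s,U,\kappa)>0$ such that the following holds for every $D>0$. Let*
$$\Theta=\{\theta\in\mathcal B:\ D\|J\|_\infty\le c_0\},\tag{1}$$
*and let $\Theta_{\rm iso}$ be its isotropic part. Then:*

1. $\mathcal R_N(a;\Theta_{\rm iso},\Omega)\asymp N^{-s/(2s+d+2)}$.
2. $\mathcal R_N(a;\Theta,\Omega)\asymp N^{-s/(2s+d+4)}$ *if $d\ge2$.*
3. $\mathcal R_N(b;\Theta_{\rm iso},\Omega)\asymp\mathcal R_N(b;\Theta,\Omega)\asymp N^{-(s-1)/(2s+d+2)}$.

*The lower bounds hold already for $\mu=1$, $J=0$ and $A=I$ outside $\Omega$. The lower bound in 2 holds even if, in addition, $b=0$.*

In particular, the minimax rate in the model of [1, 9] is $N^{-s/(2s+d+2)}$. The Nyquist condition (1) admits all reversible members of $\mathcal B$ at every lag. It admits all of $\mathcal B$ at every fixed lag below a threshold.

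**Theorem 2 (rates up to the boundary).** *Let $\Theta_0$ be the reversible isotropic part of $\mathcal B$. For every $D>0$,*
$$\mathcal R_N(a;\Theta_0,\mathcal O)\asymp R_N^{-s},\qquad \mathcal R_N(b;\Theta_0,\mathcal O)\asymp R_N^{1-s},$$
*where*
$$R_N=\begin{cases}N^{1/(2s+4)},&d=1,\\ (N/\log N)^{1/(2s+4)},&d=2,\\ N^{1/(2s+d+2)},&d\ge3.\end{cases}$$
*The lower bounds hold already for $\mu=1$.*

Thus nothing needs to be known near the boundary. The boundary costs a power of $N$ for $d=1$, a power of $\log N$ for $d=2$, and nothing for $d\ge3$.

**Theorem 3 (beyond the Nyquist condition).**

*(a) Let $D>0$. If $\theta,\tilde\theta\in\mathcal B$ give the same law of $(X_0,X_D)$, then $a=\tilde a$, and $b-\tilde b$ generates a flow of $\mu$-preserving isometries of $(\overline{\mathcal O},a^{-1})$.*

*(b) There are estimators, depending only on $\mathcal B$, $\Omega$ and $D$, with the following property. If $\theta\in\mathcal B$ admits no nontrivial flow as in (a), then for all $D$ outside a finite union of arithmetic progressions, their risks at $\theta$ are at most of the orders in Theorem 1(2) and 1(3).*

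*(c) On the ball in $\mathbb R^3$, for large $D$, parts 2 and 3 of Theorem 1 both fail if $\Theta$ is replaced by $\mathcal B$.*

Our estimators are minimum-distance estimators that use $s$, and we make no claim about computational cost. We do not determine boundary rates outside $\Theta_0$.

**Method.** We build on an idea of Liu, Chang and Hu [8], who studied linear functionals in the Darcy problem. There the rate is decided by the transport operator $h\mapsto\operatorname{div}(h\nabla u)$ near the zero of $\nabla u$. They invert it along the backward flow, compare parameters through an exact identity, and superpose perturbations over flow-adapted shells. At the elbow all shells contribute equally.

We reduce the sampled diffusion to a finite system of Darcy problems, whose potentials are generalised eigenfunctions of $L$. Interior critical points can be avoided by passing from one potential to another. At the boundary, however, all normal derivatives vanish. The normal part of the transport operator becomes $\partial_t(t\,\cdot)$, where $t$ is the distance to the boundary. At frequency $R$, the shell $t\asymp m/R$ then contributes variance $R^4m^{d-2}/N$, which explains the elbow at $d=2$.

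The use of several eigenfunctions comes from [1]. Lemmas 2 and 5 extend the pseudo-linearisation and information bounds of [9]. Pointwise elimination from the derivatives of several solutions appears in [2].

## 3. Standard facts

Functions may be complex-valued, and $\|\cdot\|$ is the $L^2$ norm unless stated otherwise. Constants are uniform over $\mathcal B$ and independent of $N$. Put $r=s-2>d/2$. Then $A,\mu\in C^2$, $J\in C^1$ and $H^{s+1}\subset C^3$, all up to the boundary. Let $W^{k,p}_A$ consist of the functions in $W^{k,p}$ that satisfy the boundary condition.

**(F1)** If $\sigma>d/2$ and $0\le\tau\le\sigma$, multiplication $H^\sigma\times H^\tau\to H^\tau$ is bounded. Functions that are bounded in $H^\sigma$ and bounded away from zero have reciprocals bounded in $H^\sigma$.

**(F2)** The map $1-L:W_A^{k+2,p}\to W^{k,p}$ is an isomorphism for $k=0,1$ and $2\le p<\infty$ [6, Ch. 2]. Moreover
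$$\|(1-L)^{-1}g\|_{H^{\sigma+2}}\le C\|g\|_{H^\sigma},\qquad 0\le\sigma\le s-1.$$
This is the usual elliptic estimate, obtained by freezing coefficients and using (F1).

**(F3)** Integration by parts gives $\operatorname{Re}\langle Lu,u\rangle_{L^2(\mu)}=-\int A\nabla u\cdot\nabla\bar u$. The numerical range of $L$ in $L^2(\mu)$ lies in the convex set
$$\{z:\ \operatorname{Re}z\le0,\ |\operatorname{Im}z|\le\kappa^{-1}\|J\|_\infty|\operatorname{Re}z|^{1/2}\}.$$
Hence the $e^{tL}$ are uniformly analytic contraction semigroups, and (F2) gives $\|P\|_{L^2\to H^{s+1}}\le C$. By Poincaré's inequality, $P$ has norm at most $e^{-cD}$ on the centred functions in $L^2(\mu)$.

**(F4)** $\mathcal B$ is compact in the topology of uniform convergence. In this topology $(1-L)^{-1}$ and $P$ depend norm-continuously on $\theta$, by the energy estimate and Cauchy's formula.

**(F5)** For a continuous positive definite matrix field $B$ on $\overline{\mathcal O}$, put $\mathsf v(B)=\int\det(B/\mu)^{-1/2}$. By Weyl's law, the $k$-th eigenvalue of the form $\int B\nabla u\cdot\nabla\bar u$ on $H^1\subset L^2(\mu)$ is asymptotic to $c_d(k/\mathsf v(B))^{2/d}$.

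**(F6)** We use Keldysh's theorems [5, Ch. V, §§8, 11]. Let $H$ be a positive injective compact operator with eigenvalues $\sim ck^{-\gamma}$. Let $S$ be compact, and suppose that $H(I+S)$ is injective. Then the generalised eigenvectors of $H(I+S)$ have dense span, and its eigenvalues, counted with algebraic multiplicity, have moduli $\sim ck^{-\gamma}$.

This applies to
$$(1-L)^{-1}=(1-L_0)^{-1}\big(I+\mu^{-1}J\cdot\nabla(1-L)^{-1}\big),$$
where $L_0$ is the generator for $(A,\mu,0)$.

## 4. Reduction to a finite Darcy system

Fix a smooth open set $\Omega'$ with $\Omega\Subset\Omega'\Subset\mathcal O$, and put $\mathcal Je=(\nabla e,\nabla^2e)\in\mathbb C^d\times\mathrm{Sym}_d(\mathbb C)$.

Fix also finitely many normal-coordinate charts $(y,t)$ covering $\partial\mathcal O$. Here $t\in[0,t_0]$, with $t_0\le1$, is the distance to the boundary, and $y$ ranges over a closed ball in $(-\pi,\pi)^{d-1}$. If $\partial_\nu e=0$, write
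$$\nabla e=\sum_{j<d}\alpha_j\partial_{y_j}+\alpha_d\,t\partial_t,\qquad \alpha_d=\frac{\partial_te}{t}=\int_0^1\partial_t^2e(y,ut)\,du .$$
Put $\mathcal J_\partial e=(\alpha_1,\dots,\alpha_d,\Delta e)$ if $d\ge2$, and $\mathcal J_\partial e=\partial_te/t$ if $d=1$.

Both jet maps are bounded $C^2\to C^0$ and $H^{s+1}\to H^{s-1}$. For $\alpha_d$ this follows from Minkowski's inequality and interpolation.

**Lemma 1.** *There is $\Lambda\ge1$, independent of $D$, with the following property. Every $\theta\in\mathcal B$ has an $L$-invariant subspace $E\subset\operatorname{dom}L$ such that, with $M=L|_E$,*
$$\dim E\le\Lambda,\qquad \|M\|_{L^2(\mu)\to L^2(\mu)}\le\Lambda,\qquad \|e\|_{H^{s+1}}\le C\|e\|\quad(e\in E).$$
*Moreover, $E$ has a basis $(e_k)$ with $\|e_k\|\le C$ such that:*

*(a) Every smooth jet-valued field $\zeta$ supported in $\Omega'$ can be written as $\zeta=\sum c_k\mathcal Je_k$, with $\operatorname{supp}c_k\subset\operatorname{supp}\zeta$ and $\|c_k\|_{H^{s-1}}\le C_\zeta$.*

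*(b) If $\theta$ is isotropic, the same holds for $\mathcal J_\partial$ on each boundary chart.*

*Proof.* **Density.** Fix $\theta$, and let $\mathcal E\subset H^{s+1}$ be the span of the generalised eigenfunctions. It is dense in $L^2$ by (F6), and $(1-L)^{-1}\mathcal E=\mathcal E$. By (F2), density in $L^p$ implies density in $W^{2,p}_A$.

The space $W_A^{2,p}$ is dense in $W^{1,p}$. Indeed, a smooth $u$ is approximated by
$$u-\epsilon\chi(t/\epsilon)\,\frac{\nabla t\cdot A\nabla u}{\nabla t\cdot A\nabla t},\qquad \chi\in C_c^\infty([0,1)),\quad \chi(0)=0,\quad \chi'(0)=1 .$$
Iterating with the Sobolev embedding, we find that $\mathcal E$ is dense in $W^{1,p}$ for some $p>d$. It is therefore dense in $W_A^{3,p}\subset C^2$. So every smooth function satisfying the boundary condition is a $C^2$ limit of elements of $\mathcal E$.

**Spanning.** At an interior point, the jets of compactly supported smooth functions take every value. In the isotropic case, consider a boundary point, translated to $y=0$. Multiply the functions $y_j$, $t^2$ and $y_1^2$ by a cutoff $\chi_1(y)\chi_2(t)$ equal to one near this point. They satisfy the Neumann condition, and their jets $\mathcal J_\partial$ span at the point. For $d=1$ only $t^2$ is needed.

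By density, the jets of $\mathcal E$ span at every relevant point. By compactness of $\overline{\Omega'}$ and of the charts, a finite sum of generalised eigenspaces already has this property. Let $(\phi_k)$ be a basis of that sum.

**Uniformity.** For parameters near $\theta$, let $\Pi$ be the Riesz projection for a fixed contour enclosing exactly the chosen eigenvalues. Put $E=\operatorname{ran}\Pi$ and $e_k=\Pi\phi_k$. By (F4), $\Pi$ and $L\Pi$ are norm-continuous. This bounds $M$ locally, and iterating (F2) gives the $H^{s+1}$ bound.

By interpolation, the $e_k$ depend continuously on the parameter in $C^2$. Hence $\Gamma=\sum_k\mathcal Je_k(\mathcal Je_k)^*\ge cI$ on $\overline{\Omega'}$, throughout a neighbourhood of $\theta$. The same holds for $\mathcal J_\partial$ within the closed set of isotropic parameters. A finite cover of $\mathcal B$ makes all constants uniform.

Finally, take $c_k=(\mathcal Je_k)^*\Gamma^{-1}\zeta$ and use (F1). ∎

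Let $\tilde\theta\in\mathcal B$ be a second parameter. Define operators $V,\rho:E\to L^2$ by
$$Ve=\tilde Pe^{-DM}e-e,\qquad \rho e=\tilde L(e+Ve)-(Me+VMe).$$
Both vanish if $\tilde\theta=\theta$. By (F3), we always have $\|Ve\|_{H^{s+1}}+\|\rho e\|\le C\|e\|$.

Put $h=A-\tilde A$ and $\beta=\operatorname{div}h+J-\tilde J$. Subtract the equation $\tilde\mu\tilde L(e+Ve)=\tilde\mu(Me+VMe+\rho e)$ from $\mu Le=\mu Me$. This gives the exact identity
$$h:\nabla^2e+\beta\cdot\nabla e=\operatorname{div}(\tilde A\nabla Ve)+F_e,\tag{2}$$
where
$$F_e=\tilde J\cdot\nabla Ve+(\mu-\tilde\mu)Me-\tilde\mu\,VMe-\tilde\mu\,\rho e .$$

The next lemma is the only place where (1) is used.

**Lemma 2.** *Let $c_0=\kappa/\sqrt\Lambda$. If $\theta,\tilde\theta\in\Theta$, then $\|\rho\|\le C\|V\|$.*

*Proof.* Work in the Hilbert space of Hilbert–Schmidt operators $Y$ from $E\subset L^2(\mu)$ to $L^2(\tilde\mu)$. Its norm is uniformly equivalent to the operator norm.

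The semigroup $\mathcal S_tY=e^{t\tilde L}Ye^{-tM}$ has generator $\mathcal GY=\tilde LY-YM$. The operators $\mathcal S_t$, $t\le2D$, and $\mathcal G\mathcal S_{D/2}$ are uniformly bounded. If $\iota$ is the inclusion of $E$, then
$$V=(\mathcal S_D-1)\iota,\qquad \rho=\mathcal G\mathcal S_D\iota .$$

Let $z_k=2\pi ik/D$. We claim that
$$|k|\,\|Y\|\le C\|(\mathcal G-z_k)Y\|\qquad(k\in\mathbb Z\setminus\{0\},\ Y\in\operatorname{dom}\mathcal G).\tag{3}$$
Let $\|Y\|=1$ and $j=\kappa^{-1}\max(\|J\|_\infty,\|\tilde J\|_\infty)$. Computing in an eigenbasis of $Y^*Y$ shows that $\langle\tilde LY,Y\rangle$ and $\langle YM,Y\rangle$ are convex combinations of points in the numerical ranges of $\tilde L$ and $M$. By (F3), their real parts are $-p$ and $-q$, with $p\ge0$ and $0\le q\le\Lambda$. Their imaginary parts are at most $j\sqrt p$ and $j\sqrt q$ in modulus.

For $w=\langle\mathcal GY,Y\rangle$ we have $p\le\Lambda+|\operatorname{Re}w|$, so $|\operatorname{Im}w|\le j(2\sqrt\Lambda+|\operatorname{Re}w|)$. Therefore
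$$|z_k|\le(1+j)|w-z_k|+2j\sqrt\Lambda .$$
This proves (3) whenever $|z_k|\ge4j\sqrt\Lambda$. Under (1), that covers every $k\ne0$.

Now expand $y(t)=\mathcal G\mathcal S_{D/2+t}\iota$ in a Fourier series on $[0,D]$, with $y_k=\int_0^De^{-z_kt}y(t)\,dt$. Then
$$y_0=\mathcal S_{D/2}V,\qquad(\mathcal G-z_k)y_k=y(D)-y(0)=\mathcal G\mathcal S_{D/2}V .$$
By (3), $\|y_k\|\le C\|V\|/(1+|k|)$. Parseval's identity gives $\int_0^D\|y\|^2\le C\|V\|^2$. Since $\rho=\mathcal S_{D/2-t}\,y(t)$ for every $t\in[0,D/2]$, the lemma follows. ∎

## 5. The estimator

Eliminating between the equations (2) involves multipliers that depend on the unknown parameter. The following lemma controls all of them at once, with no logarithmic loss.

**Lemma 3.** *Let $\Theta'\subset\mathcal B$ be nonempty, and let $T\neq0$ be a Hilbert–Schmidt operator from $L^2(\mathcal O)$ to a Hilbert space. There is an estimator $\tilde\theta$ with values in $\Theta'$ such that*
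$$\delta:=\sup_{\|m\|_{H^r}\le1,\ \|\phi\|_{H^r}\le1}\big\|T\big[m(\tilde\mu\tilde P\phi-\mu P\phi)\big]\big\|$$
*satisfies $\mathbb E_\theta\delta^2\le C\|T\|_{HS}^2/N$ for all $\theta\in\Theta'$.*

*Proof.* Write $\|Tv\|^2=\sum_l|\int g_lv|^2$, where $\sum_l\|g_l\|^2=\|T\|_{HS}^2$. Let $(\phi_i)$ be an orthonormal basis of $H^r$. Point evaluations are uniformly bounded on $H^r$, so $\sum_i|\phi_i(x)|^2\le C$. Define
$$\hat q_{lij}=\frac1N\sum_{n=1}^N(g_l\phi_i)(X_{(n-1)D})\,\phi_j(X_{nD}),\qquad q_{lij}(\theta)=\mathbb E_\theta\hat q_{lij}=\int g_l\phi_i\,\mu P\phi_j .$$

Let $G_n=G(X_{(n-1)D},X_{nD})$ for a square-integrable $G$. Conditioning on $X_D$ and $X_{(n-1)D}$ and using (F3) gives $|\operatorname{Cov}(G_1,G_n)|\le e^{-cD(n-2)}\operatorname{Var}G_1$ for $n\ge2$. Hence
$$\mathbb E\|\hat q-q(\theta)\|_{\ell^2}^2\le\frac CN\,\mathbb E\sum_{l,i,j}|g_l(X_0)\phi_i(X_0)\phi_j(X_D)|^2\le\frac CN\|T\|_{HS}^2 .$$

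Choose a sequence in $\Theta'$ whose image is dense in $q(\Theta')$. Let $\tilde\theta$ be its first term that minimises $\|\hat q-q(\cdot)\|_{\ell^2}$ to within $N^{-1/2}\|T\|_{HS}$. This is measurable. By Cauchy–Schwarz and the triangle inequality,
$$\delta\le\|q(\tilde\theta)-q(\theta)\|_{\ell^2}\le2\|\hat q-q(\theta)\|_{\ell^2}+N^{-1/2}\|T\|_{HS}.\qquad∎$$

We estimate $a,b$ by $\tilde a,\tilde b$, taking for $\Theta'$ the class under consideration. The operator $T$ will be a direct sum of boundedly many components, depending on a frequency $R\ge2$. Put
$$\varepsilon=\delta+R^{-s}.$$

Call $v$ a *residual* if it is a sum of boundedly many terms $mVe$, with $\|m\|_{H^r}\le C$, $e\in E$ and $\|e\|\le C$. For $\phi=e^{-DM}e$ we have $P\phi=e$, and
$$Ve=\tilde\mu^{-1}(\tilde\mu\tilde P\phi-\mu P\phi)-\tilde\mu^{-1}e\,(\tilde\mu\tilde P1-\mu P1).$$
By (F1), it follows that
$$\|Tv\|\le C\delta\quad\text{for every residual }v.\tag{4}$$

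Enclose $\overline{\mathcal O}$ in an open cube, regarded as a torus. Let $Q_R$ be the Fourier projection onto frequencies at most $R$. Let $\Pi_R$ be the orthogonal projection in $L^2(\mathcal O)$ onto the restrictions of functions in $\operatorname{ran}Q_R$. Sobolev extension gives $\|v-\Pi_Rv\|\le CR^{-\sigma}\|v\|_{H^\sigma}$.

We always include in $T$ the component $R\,\Pi_R$, whose squared Hilbert–Schmidt norm is $O(R^{d+2})$. For $\|e\|\le C$, this gives
$$\|\mu-\tilde\mu\|\le C\varepsilon,\qquad\|Ve\|\le C\varepsilon/R,\qquad\|Ve\|_{H^1}\le C\big(R\|Ve\|+R^{-s}\big)\le C\varepsilon .\tag{5}$$
Lemma 2 now yields $\|F_e\|\le C\varepsilon$. Also, pointwise,
$$|a-\tilde a|\le C(|h|+|\mu-\tilde\mu|),\qquad|b-\tilde b|\le C(|\beta|+|\mu-\tilde\mu|).$$
It therefore suffices to bound $h$ and $\beta$.

For $\|c\|_{H^{s-1}}\le C$, we have
$$c\operatorname{div}(\tilde A\nabla Ve)=\sum_{i,j}\Big(\partial_i\partial_j(c\tilde A_{ij}Ve)-\partial_i\big(\partial_j(c\tilde A_{ij})\,Ve\big)\Big)-\nabla c\cdot\tilde A\nabla Ve .$$
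The last term has norm at most $C\varepsilon$ by (5). Thus, for $c_k$ as in Lemma 1, identity (2) gives
$$\sum_kc_k(h:\nabla^2e_k+\beta\cdot\nabla e_k)=\sum_{|\alpha|\le2}\partial^\alpha v_\alpha+F,\qquad v_\alpha\text{ residuals},\quad\|F\|\le C\varepsilon .\tag{6}$$
All terms are supported in $\bigcup_k\operatorname{supp}c_k$, and $v_\alpha\in H^{|\alpha|}$ if $d\ge2$.

We call a function *controlled* if it has the form of the right-hand side of (6). This form is preserved by smooth changes of coordinates. From (4) we obtain the rule used in all upper bounds:

> **(★)** If $w$ is controlled, $\|B\|_{L^2\to L^2}\le C$, and the operators $B\partial^\alpha$, $|\alpha|\le2$, are components of $T$, then $\|Bw\|\le C\varepsilon$.

Restrictions to charts and extensions by zero are left implicit.

## 6. Upper bounds

### 6.1 Theorem 1

By Lemma 1(a) and (6), the entries of $\chi h$ and $\chi\beta$ are controlled for every fixed $\chi\in C_c^\infty(\Omega')$. Take $\chi=1$ on $\Omega$.

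Apply (★) with $B=Q_R$. Then $\|T\|_{HS}^2\le CR^{d+4}$. Since $h$ is bounded in $H^s$ and $\beta$ in $H^{s-1}$,
$$\mathbb E\|\chi h\|^2\le C\big(R^{d+4}/N+R^{-2s}\big),\qquad \mathbb E\|\chi\beta\|^2\le C\big(R^{d+4}/N+R^{2-2s}\big).$$
The choices $R=N^{1/(2s+d+4)}$ and $R=N^{1/(2s+d+2)}$ prove the upper bounds in parts 2 and 3.

On $\Theta_{\rm iso}$ we regard $h$ as a scalar. The currents are divergence-free, so $\Delta h=\operatorname{div}\beta$. Hence
$$(1-\Delta)(\chi h)=\chi h+\beta\cdot\nabla\chi+h\Delta\chi-\operatorname{div}(\chi\beta+2h\nabla\chi).$$
The right-hand side consists of controlled functions and their first derivatives. Apply (★) with $B=Q_R(1-\Delta)^{-1}\partial^\gamma$, $|\gamma|\le1$. Now $\|T\|_{HS}^2\le CR^{d+2}$, and
$$\|\chi h\|\le C\varepsilon.\tag{7}$$
The choice $R=N^{1/(2s+d+2)}$ proves the upper bound in part 1.

### 6.2 The transport inverse at the boundary

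For $\lambda\ge0$ and $g\in L^2(\mathbb R_+)$, put
$$S_\lambda g(t)=\int_0^1u^\lambda g(ut)\,du=t^{-\lambda-1}\int_0^tx^\lambda g(x)\,dx .$$
The operator $S_0$ is the transport inverse of [8] for the potential $t^2/2$. Minkowski's inequality, Cauchy–Schwarz and differentiation give
$$\|S_\lambda\|\le(\lambda+\tfrac12)^{-1},\qquad|S_\lambda g(t)|\le\frac{\|g\|}{\sqrt{(2\lambda+1)t}},\qquad t\,\partial_tS_\lambda=1-(\lambda+1)S_\lambda .\tag{8}$$
Direct calculation also gives
$$S_\lambda\big(\partial_t(tg)+\lambda g\big)=g,\qquad S_\lambda\partial_t^j=\partial_t^jS_{\lambda-j}\quad(j\le\lambda).\tag{9}$$
No boundary condition at $t=0$ is needed in (9).

Choose $k\in C_c^\infty(1,2)$ with integral one and vanishing moments of orders $1,\dots,\lceil s\rceil$. Put $k_R=Rk(R\,\cdot)$, and define $K_R:L^2(\mathbb R_+)\to L^2(0,1)$ by
$$K_Rg(t)=\int k_R(x-t)g(x)\,dx.$$

**Lemma 4.** *For $2\le\lambda\le2R$ and integers $i,j\ge0$ with $i+j\le2$,*
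$$\lambda^{2i}\|K_RS_\lambda\partial_t^j\|_{HS}^2\le CR^4/\lambda .$$

*Proof.* Let $n_j(t)$ be the norm of the functional $g\mapsto K_R\partial_t^jS_{\lambda-j}g(t)$. By (9), the squared Hilbert–Schmidt norm is $\int_0^1n_j^2$. Moving all derivatives onto $k_R$ and using (8) gives $n_j(t)\le CR^{j+1/2}/\lambda$.

For $j\ge1$, we may instead move only $j-1$ derivatives and use the last identity in (8). This gives $n_j(t)\le CR^{j-1/2}/t$. Together, $n_j(t)\le CR^{j+1/2}/(\lambda+Rt)$, so $\int n_j^2\le CR^{2j}/\lambda$.

For $j=0$, the pointwise bound in (8) gives $n_0(t)\le C(\lambda t)^{-1/2}$. Multiplying the two bounds for $n_0$ yields $\int n_0^2\le CR^{1/2}\lambda^{-3/2}$.

In both cases the claim follows from $\lambda\le2R$. ∎

### 6.3 Theorem 2

Here $J=\tilde J=0$ and $h$ is scalar, so the left-hand side of (2) is $\operatorname{div}(h\nabla e)$.

Choose $\Omega$ so that it covers $\overline{\mathcal O}$ together with the boundary charts, and take a subordinate partition of unity. The interior piece is bounded by (7). Let $w=\chi h$ be a boundary piece, regarded as a function on $\mathbb T^{d-1}\times\mathbb R_+$.

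**The case $d\ge2$.** We have
$$\operatorname{div}(h\nabla e)=\mathcal J_\partial e\cdot(\partial_{y_1}h,\dots,\partial_{y_{d-1}}h,\ t\partial_th,\ h).$$
By Lemma 1(b) and (6), the functions $w$, $\partial_{y_j}w$ and $\partial_t(tw)$ are controlled.

Let $B$ act on the tangential Fourier mode $\eta\in\mathbb Z^{d-1}$ as $K_RS_{|\eta|+2}$ if $|\eta|\le R$, and as zero otherwise. It is uniformly bounded. By Lemma 4, for $|\alpha|\le2$,
$$\|B\partial^\alpha\|_{HS}^2\le CR^4\sum_{|\eta|\le R}\frac1{|\eta|+2}\le C\begin{cases}R^4\log R,&d=2,\\R^{d+2},&d\ge3.\end{cases}\tag{10}$$

Let $Q_R^y$ be the projection onto the modes $|\eta|\le R$. By (9), the corresponding modes of $w$ satisfy
$$K_Rw_\eta=K_RS_{|\eta|+2}\big(\partial_t(tw_\eta)+2w_\eta+|\eta|w_\eta\big).$$
Parseval's identity and (★) give
$$\|K_RQ^y_Rw\|\le\|B\partial_t(tw)\|+2\|Bw\|+\sum_j\|B\partial_{y_j}w\|\le C\varepsilon .$$

For the bias, extend $w$ boundedly to $H^s(\mathbb T^{d-1}\times\mathbb R)$. The symbol of $K_R$ is $1+O(|\xi/R|^s)$, and for $t>0$ the operator uses only values at positive $t$. Hence $\|w-K_RQ_R^yw\|\le CR^{-s}$, and so $\|w\|\le C\varepsilon$.

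**The case $d=1$.** Both $e$ and $Ve$ satisfy the Neumann condition. Integrating (2) from the endpoint gives
$$h\,\partial_te=\tilde A\,\partial_tVe+tS_0F_e.$$
By Lemma 1(b), choose $c_k$ with $\sum c_k\partial_te_k=t\chi$. Then
$$w=t^{-1}(\partial_tv_1+v_0)+\sum_kc_kS_0F_{e_k},$$
where $v_1=\sum c_k\tilde A\,Ve_k$ and $v_0=-\sum\partial_t(c_k\tilde A)\,Ve_k$ are residuals. The last sum has norm at most $C\varepsilon$ by (8).

Include in $T$ the operators $K_Rt^{-1}\partial_t^j$, $j=0,1$. Their kernels $(-\partial_x)^j[k_R(x-t)/x]$ are supported in $x\ge t+1/R$. They have $L^2(dx)$ norm at most $CR^{3/2}/(t+1/R)$, so the squared Hilbert–Schmidt norms are $O(R^4)$. By (4) and the bias bound, again $\|w\|\le C\varepsilon$.

**Conclusion.** In every dimension $\|h\|\le C\varepsilon$. Interpolation gives $\|\beta\|=\|\nabla h\|\le CR\varepsilon$. The quantity $\|T\|_{HS}^2$ is $O(R^4)$ for $d=1$ and is bounded as in (10) for $d\ge2$. With $R=R_N$, Lemma 3 gives $\mathbb E\varepsilon^2\le CR_N^{-2s}$. This proves the upper bounds in Theorem 2. ∎

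## 7. Lower bounds

In this section all functions are real, $\mu=1$, $J=0$, and $A=I$ near $\partial\mathcal O$. Thus $a=A$ and $b=\operatorname{div}A$. Let $p_A$ be the transition density. For a symmetric matrix field $h$, define the transport seminorm
$$[h]=\sup\Big\{\Big|\int h\nabla e\cdot\nabla\varphi\Big|:\ \|e\|_{H^{s+1}}\le1,\ \|\varphi\|_{H^2}\le1,\ \partial_\nu e=\partial_\nu\varphi=0\Big\}.$$

**Lemma 5.** *For two such parameters in $\mathcal B$, $\|p_A-p_{\tilde A}\|_{L^2(\mathcal O^2)}\le C[A-\tilde A]$.*

*Proof.* Let $(e_k,\lambda_k)$ and $(\tilde e_l,\tilde\lambda_l)$ be complete orthonormal eigensystems of $-L$ and $-\tilde L$, indexed from zero. Put $h=A-\tilde A$ and
$$H_{kl}=\int h\nabla e_k\cdot\nabla\tilde e_l=(\lambda_k-\tilde\lambda_l)\langle e_k,\tilde e_l\rangle .$$
The squared norm to be bounded is $\sum_{k,l}(e^{-D\lambda_k}-e^{-D\tilde\lambda_l})^2\langle e_k,\tilde e_l\rangle^2$.

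For $0\le x\le x'$ we have $e^{-Dx}-e^{-Dx'}\le Ce^{-Dx/2}(x'-x)/(1+x')$. So the terms with $\lambda_k\le\tilde\lambda_l$ contribute at most
$$C\sum_ke^{-D\lambda_k}\sum_l\frac{H_{kl}^2}{(1+\tilde\lambda_l)^2}.$$
By (F2), $\varphi=\sum_lz_l\tilde e_l/(1+\tilde\lambda_l)$ satisfies $\|\varphi\|_{H^2}\le C\|z\|_{\ell^2}$. By duality, the inner sum is at most $C[h]^2\|e_k\|_{H^{s+1}}^2$.

The outer sum is then uniformly bounded by $C[h]^2$. Indeed, $\|e_k\|_{H^{s+1}}\le C(1+\lambda_k)^{s+1}$ by (F2), and $\lambda_k\ge ck^{2/d}$ by comparison with the Laplacian. The remaining terms are treated symmetrically. ∎

**Lemma 6.** *Let $R=R(N)\to\infty$. Let $(\psi_i)$ be a finite family of smooth symmetric matrix fields, compactly supported in the open set on which the loss is measured. Suppose that there are $\sigma_i>0$ such that, for all real vectors $z$,*
$$[\psi_i]\le C\sigma_i,\qquad\sum_i\sigma_i^{-2}\asymp NR^{-2s},\qquad\Big\|\sum z_i\psi_i\Big\|\asymp|z|,\qquad\Big\|\sum z_i\psi_i\Big\|_{H^s}\le CR^s|z| .$$
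*Then the minimax risk for $a$, over the members of $\mathcal B$ with $A\in I+\operatorname{span}(\psi_i)$, is at least $cR^{-s}$. If also $\|\operatorname{div}\sum z_i\psi_i\|\ge cR|z|$, the risk for $b$ is at least $cR^{1-s}$.*

*Proof.* We use Assouad's method. For $\omega_i\in\{0,1\}$, put
$$A_\omega=I+\gamma N^{-1/2}\sum_i\omega_i\sigma_i^{-1}\psi_i.$$
Then $\|A_\omega-I\|_{H^s}\le C\gamma$, so these parameters lie in $\mathcal B$ for small $\gamma$.

We have $[A_\omega-I]\le C\|A_\omega-I\|\le CR^{-s}$. By Lemma 5, $p_{A_\omega}\to p_I$ in $L^2$, uniformly in $\omega$. The eigenfunction expansion bounds $p_{A_\omega}$ in $C^1$, so the convergence is also uniform on $\overline{\mathcal O}^2$. The Neumann heat kernel $p_I$ is strictly positive there. Hence $p_{A_\omega}\ge c$ for large $N$.

If $\omega,\omega'$ differ in one coordinate, the Kullback–Leibler divergence between the laws of the samples is at most
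$$N\iint\frac{(p_{A_\omega}-p_{A_{\omega'}})^2}{p_{A_{\omega'}}}\le C\gamma^2\le\tfrac12 .$$
By Pinsker's inequality, under the uniform prior every estimator of $\omega_i$ errs with probability at least $1/4$.

Given $\hat a$, let $A_{\hat\omega}$ be a nearest hypothesis in the loss norm. Then
$$\|\hat a-A_\omega\|^2\ge\tfrac14\|A_{\hat\omega}-A_\omega\|^2\ge c\gamma^2N^{-1}\sum_i\sigma_i^{-2}\mathbf 1\{\hat\omega_i\ne\omega_i\}.$$
The average squared risk is therefore at least $cR^{-2s}$. The same argument applied to $\operatorname{div}A_\omega$ gives the bound for $b$. ∎

We now construct three families. In each of them, for any fixed coordinate derivative, the derivatives of distinct members are orthogonal. The norm conditions of Lemma 6 then follow by scaling and interpolation. So does the divergence condition for the scalar families. It remains to bound the seminorms.

**Interior, scalar.** Fix a nonzero $\xi\in C_c^\infty(B_1)$. Take $\asymp R^d$ functions $\xi_i=R^{d/2}\xi(R(\cdot-x_i))$ with disjoint supports in $\Omega$, and put $\psi_i=R^{-1}(\partial_1\xi_i)I$.

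Since $\|\nabla e\cdot\nabla\varphi\|_{H^1}\le C$, one integration by parts gives $[\psi_i]\le CR^{-1}$. Thus $\sum\sigma_i^{-2}\asymp R^{d+2}$, and we take $R=N^{1/(2s+d+2)}$. This proves the lower bounds in Theorem 1(1) and 1(3), and in Theorem 2 for $d\ge3$. A similar family is used in [1, 9] for the transition operator.

**Interior, matrix-valued.** Let $d\ge2$. Take the Airy stress tensors
$$\psi_i=R^{-2}\begin{pmatrix}\partial_2^2\xi_i&-\partial_1\partial_2\xi_i\\-\partial_1\partial_2\xi_i&\partial_1^2\xi_i\end{pmatrix}\oplus0_{d-2}.$$
They are divergence-free, so all hypotheses have $b=0$, and
$$\int\psi_i\nabla e\cdot\nabla\varphi=-\int\psi_i:(\varphi\nabla^2e).$$
Since $s-1>\max(2,d/2)$, (F1) gives $\|\varphi\nabla^2e\|_{H^2}\le C$. Two more integrations by parts yield $[\psi_i]\le CR^{-2}$.

Thus $\sum\sigma_i^{-2}\asymp R^{d+4}$. Taking $R=N^{1/(2s+d+4)}$ completes the proof of Theorem 1. ∎

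**Boundary shells.** Let $d=2$, and let $y$ be arclength on a boundary component of length $\ell$. On the collar $t\le t_0$, the metric is $dt^2+\jmath^2dy^2$, with $\jmath$ smooth and positive. Fix a nonzero $\xi\in C_c^\infty(0,1)$. For integers $1\le n\le m\le t_0R-1$, define the scalar fields
$$\Psi_{mn}=R^{1/2}\xi(Rt-m)\cos(2\pi ny/\ell),\qquad\psi_{mn}=R^{-2}\partial_t^2\Psi_{mn}.$$
We claim that $[\psi_{mn}]\le Cm/R^2$. Dropping indices,
$$\int\psi\nabla e\cdot\nabla\varphi=\iint\psi\,\jmath\,e_t\varphi_t\,dy\,dt+\iint\psi\,g\,\varphi_y\,dy\,dt,\qquad g=\jmath^{-1}e_y .$$

For the first term, integrate by parts once in $t$. The result is at most $CR^{-1}\|\partial_t(\jmath e_t\varphi_t)\|_{L^2(\Sigma)}$, where $\Sigma=\{t\le(m+1)/R\}$. Both $e_t$ and $\varphi_t$ vanish at $t=0$, so
$$\|e_t\|_{L^\infty(\Sigma)}\le Cm/R,\qquad\|\varphi_t\|_{L^2(\Sigma)}\le C(m/R)\|\varphi_{tt}\|_{L^2(\Sigma)}.$$
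The first term is therefore at most $Cm/R^2$.

For the second term, integrate by parts once in $y$ and twice in $t$. By (F1), the result is at most
$$CR^{-2}\big(\|\Psi_y\|\,\|g\varphi\|_{H^2}+\|\Psi\|\,\|g_y\varphi\|_{H^2}\big)\le Cn/R^2 .$$
This proves the claim.

With $\sigma_{mn}=m/R^2$, every dyadic shell in $m$ contributes equally:
$$\sum_{m,n}\sigma_{mn}^{-2}=R^4\sum_{m\le t_0R-1}\frac1m\asymp R^4\log R .$$
Lemma 6 applies with $R=(N/\log N)^{1/(2s+4)}$.

For $d=1$, use the single function $\psi=R^{1/2}\xi''(Rt-1)$. Only the first term occurs, with $m=1$, so $[\psi]\le CR^{-2}$. Lemma 6 applies with $R=N^{1/(2s+4)}$. This completes the proof of Theorem 2. ∎

## 8. Proof of Theorem 3

**(a)** Equality of the laws gives $\mu=\tilde\mu$ and $P=\tilde P$.

Let $E_\tau$ be the sum of the generalised eigenspaces of $P$ for eigenvalues of modulus at least $e^{-D\tau}$. It is finite-dimensional and invariant under both semigroups, hence under $L$ and $\tilde L$. For either generator, it is the sum of the generalised eigenspaces with $\operatorname{Re}\lambda\ge-\tau$.

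Let $u_1,\dots,u_n$ be an $L^2(\mu)$-orthonormal basis of $E_\tau$. For a continuous positive definite field $B$, put
$$\mathsf e_\tau(B)=\sum_i\int B\nabla u_i\cdot\nabla\bar u_i .$$
This is linear in $B$ and independent of the basis. By (F3),
$$\mathsf e_\tau(A)=-\operatorname{Re}\operatorname{tr}L|_{E_\tau}=-D^{-1}\log\big|\det P|_{E_\tau}\big|=\mathsf e_\tau(\tilde A).$$

By (F3), large eigenvalues satisfy $-\operatorname{Re}\lambda\sim|\lambda|$. Thus (F5) and (F6) give, as $\tau\to\infty$,
$$\mathsf e_\tau(A)\sim c_d'\,n^{1+2/d}\,\mathsf v(A)^{-2/d},$$
and likewise for $\tilde A$. Hence $\mathsf v(A)=\mathsf v(\tilde A)$. For arbitrary $B$, Ky Fan's minimum principle and (F5) give
$$\mathsf e_\tau(B)\ge(c_d'+o(1))\,n^{1+2/d}\,\mathsf v(B)^{-2/d}.$$

We deduce the following rigidity statement:
$$\text{if }\mathsf e_\tau(B)=\mathsf e_\tau(A)\text{ for all }\tau\text{ and }\mathsf v(B)=\mathsf v(A),\text{ then }B=A.\tag{11}$$
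Indeed, $\mathsf e_\tau(\frac{A+B}2)=\mathsf e_\tau(A)$, so the two asymptotic relations force $\mathsf v(\frac{A+B}2)\ge\mathsf v(A)=\mathsf v(B)$. Since $\det^{-1/2}$ is strictly convex on positive definite matrices, $B=A$. In particular $\tilde A=A$, and so $\tilde a=a$.

Now $Z=b-\tilde b=(J-\tilde J)/\mu$ is a $C^1$ field, tangent to the boundary, with $\operatorname{div}(\mu Z)=0$. Its flow $\Phi_t$ preserves $\mu$. The operator $Z\cdot\nabla=L-\tilde L$ preserves $E_\tau$, so composition with $\Phi_t$ acts on $E_\tau$ as the exponential of this operator. Thus $(u_i\circ\Phi_t)$ is another orthonormal basis of $E_\tau$.

Put $a_t=(d\Phi_t\,a\,d\Phi_t^{\top})\circ\Phi_t^{-1}$. A change of variables gives $\mathsf e_\tau(\mu a_t)=\mathsf e_\tau(A)$ and $\mathsf v(\mu a_t)=\mathsf v(A)$. By (11), $a_t=a$. Hence each $\Phi_t$ is an isometry.

**(b)** Use the estimators of §6.1 with $\Theta'=\mathcal B$. Constants may now depend on $\theta$. Condition (1) was used only to obtain $\|\rho\|\le C\varepsilon$, and the bounds (5) hold without it.

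Exclude those $D$ for which $\lambda+2\pi ik/D$ is an eigenvalue of $L$ for some eigenvalue $\lambda$ of $M$ and some integer $k\neq0$. By (F3), each vertical line contains only finitely many eigenvalues of $L$. So the excluded lags form a finite union of arithmetic progressions.

The proof of Lemma 2 gives (3) for all large $|k|$, uniformly in $\tilde\theta$. Consider the finitely many remaining $k\ne0$. By (F4), the resolvents $(\tilde L-\lambda-z_k)^{-1}$, $\lambda\in\operatorname{spec}M$, are uniformly bounded for $\tilde\theta$ in an open neighbourhood $\mathcal N$ of $\theta$. In an orthonormal basis $(u_i)$ of $E$ that makes $M$ triangular,
$$((\mathcal G-z_k)Y)u_i=(\tilde L-M_{ii}-z_k)Yu_i-\sum_{j<i}M_{ji}Yu_j .$$
Induction on $i$ proves (3) for these $k$. As in Lemma 2, $\|\rho\|\le C\|V\|\le C\varepsilon$ for $\tilde\theta\in\mathcal N$.

For the other values of $\tilde\theta$, consider
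$$\sup_{\|\phi\|_{H^r}\le1}\|\tilde\mu\tilde P\phi-\mu P\phi\|.$$
This is continuous in $\tilde\theta$, and by (a) it vanishes only at $\theta$. It is therefore bounded below on the compact set $\mathcal B\setminus\mathcal N$. On the other hand it is at most $C\varepsilon$, by the component $R\,\Pi_R$ and the bound $\|\mu P\phi\|_{H^s}\le C$.

So $\varepsilon\ge c$ when $\tilde\theta\notin\mathcal N$, and then $\|\rho\|\le C\le C'\varepsilon$ holds trivially.

**(c)** Centre the ball at the origin. Let $Z_1,Z_2,Z_3$ be the generators of the rotations about the coordinate axes. Put
$$\mu=1,\qquad J=(2\pi/D)Z_3,\qquad A_\epsilon=I+\epsilon(Z_1Z_1^\top-Z_2Z_2^\top).$$
These parameters lie in $\mathcal B$ for large $D$ and small $\epsilon\ge0$. Regarding the $Z_i$ as derivations, the generator is $\Delta+(2\pi/D)Z_3+\epsilon G$, with $G=Z_1^2-Z_2^2$ and Neumann boundary conditions.

The $Z_i$ preserve each eigenspace of the Neumann Laplacian. On the eigenspace with eigenvalue $-\lambda$, we have $\|G\|\le C\lambda$ and
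$$P_\epsilon=e^{-D\lambda}\exp(2\pi Z_3+D\epsilon G).$$
In particular $P_0=e^{D\Delta}$. So the drift is not identified on $\mathcal B$, and part 3 fails.

Conjugation by a quarter turn about the third axis changes $G$ to $-G$. The term linear in $\epsilon$ in the Dyson series is the average of $G$ over a full turn, so it vanishes. On the eigenspace, therefore,
$$\|P_\epsilon-P_0\|\le C\epsilon^2\lambda^2e^{-D\lambda(1-C\epsilon)}.$$
Summing over eigenspaces gives $\|P_\epsilon-P_0\|_{HS}\le C\epsilon^2$.

The Kullback–Leibler divergence between the samples is then at most $CN\epsilon^4$. Le Cam's two-point bound with $\epsilon=cN^{-1/4}$ gives $\mathcal R_N(a;\mathcal B,\Omega)\ge cN^{-1/4}$. Since $s>7/2$, this is of larger order than $N^{-s/(2s+7)}$, so part 2 fails. ∎
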